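\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\m}{\mathfrak m}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{On the topological stability of generic projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that almost every linear projection to $\R^p$ of any compact submanifold of $\R^m$ is topologically stable. There is no restriction on the dimensions and no genericity assumption on the submanifold. This extends Mather's theorem on generic projections from the nice dimensions to all dimensions, with topological stability in place of smooth stability. The main step is to show that the canonical Whitney strata of a holomorphic stable map-germ are modular. We do this without any classification, using Lipschitz vector fields tangent to the strata.
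\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnote[0]{2020 Mathematics Subject Classification 58K15, 58K25, 57R45, 32S15.}

\section{Introduction}\label{sec:intro}

Let $N\subset\R^m$ be a compact smooth submanifold of dimension $n$, without boundary. A smooth map $g:N\to\R^p$ is called {\it stable} if every map close enough to $g$ in the $C^\infty$-topology has the form $k\circ g\circ h^{-1}$, with $h$ and $k$ diffeomorphisms. It is called {\it topologically stable} if this holds with homeomorphisms $h$ and $k$.

The maps on $N$ that arise first in geometry are its linear projections. Their singularities describe how $N$ touches affine subspaces, and their critical values form the apparent contours of $N$. Mather proved in \cite{matherGP} that, for every $N$, almost all linear projections to $\R^p$ are stable when $(n,p)$ lies in the nice dimensions. This was extended to projections of stable maps in \cite{brucekirk} and to linear perturbations of a given map in \cite{ichiki}.

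Outside the nice dimensions stable maps are not dense (\cite{matherStab}), but topologically stable maps are, by the theorem of Thom and Mather (\cite{gwpl,matherStrat}). That theorem uses perturbations of high order and gives no information about the projections of a given $N$. This leaves the question of whether generic projections are always topologically stable. The closest earlier work is that of du Plessis and Wall \cite{dpw} on generic projections in the larger range of the semi-nice dimensions. For a fixed value of $p-n$, that range still contains only finitely many pairs $(n,p)$. To our knowledge the general case has remained open.

In arbitrary dimensions, Mather showed that generic projections are transverse to the {\it modular} submanifolds of multi-jet spaces. Roughly speaking, these are the invariant submanifolds whose tangent spaces are modules over the functions on the source. Contact orbits and Thom--Boardman strata are examples. Related arguments bound the fibres of generic projections of projective varieties, see \cite{be,ran}. The strata that govern topological stability, however, are defined by Whitney conditions and have no explicit description in general.

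In this paper we answer the question affirmatively for all $(n,p)$. We prove in Theorem \ref{theo:main} that {\it for any smooth map $f:N\to\R^p$ and almost every linear map $\ell:\R^m\to\R^p$, the map $f+\ell|_N$ is topologically stable}. Projections are the case $f=0$.

Our approach resembles the way Oset Sinha and Tari \cite{osettari}, following Bruce and West \cite{brucewest}, treat the projections of a cuspidal edge. They keep a singular model fixed, let the flat objects move, and reduce versality to a computation with the vector fields tangent to the model. Here the fixed model is a stable unfolding together with its stratified discriminant, as in \cite{damonKV}, and the flat objects are the $p$-planes in its target that induce the maps $f+\ell|_N$. Because of moduli, there are too few smooth vector fields tangent to this model. We use instead the Lipschitz vector fields of Mostowski \cite{mostowski} and Parusi\'nski \cite{parusinski}.

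In \S\ref{sec:invariant} we consider analytic sets whose tangent spaces are preserved by a field of endomorphisms. We show that their intersections, singular sets and Whitney faults have the same property. This is the main new ingredient. We deduce in \S\ref{ssec:complex} that the canonical strata of a holomorphic stable germ are modular, and obtain as a by-product a topological triviality theorem for unfoldings of general homogeneous polynomials. We pass to real maps in \S\ref{ssec:real}. In \S\ref{sec:projections} we show that generic projections have finite singularity type, and in \S\ref{ssec:stability} that they are topologically stable.

\section{Preliminaries}\label{sec:prel}

We collect here the known results that we need on stable maps (\S\ref{ssec:stable}) and on stratifications (\S\ref{ssec:tools}). ``Almost every'' refers to Lebesgue measure.

\subsection{Stable maps}\label{ssec:stable}

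The {\it critical set} $\Sigma$ of a smooth or holomorphic map $G$ is the set of points where $dG$ is not surjective. It is the whole source when the target has larger dimension. We write $\Sigma_y=\Sigma\cap G^{-1}(y)$. When $\Sigma_y$ is finite, we call the multi-germ of $G$ at $\Sigma_y$ the {\it germ of $G$ over $y$}.

Let $g$ be a multi-germ with target point $y$ in a manifold $P$. Denote by $\theta$ the module of vector fields on the source and by $\theta(g)$ that of vector fields along $g$. The quotient
$$
Q(g)=\theta(g)\big/\big(dg(\theta)+g^*(\m_y)\,\theta(g)\big)
$$
is a module over the ring of function germs on the source. The formula $\rho(\eta(y))=[\eta\circ g]$, for vector fields $\eta$ on $P$, defines a linear map
$$
\rho:T_yP\to Q(g).
$$
The germ $g$ has {\it finite singularity type} if $\dim Q(g)<\infty$. It is {\it stable} if each element of $\theta(g)$ has the form $dg(\xi)+\eta\circ g$. A map is {\it locally stable} if, for every $y$, the set $\Sigma_y$ is finite and the germ over $y$ is stable. The following facts are due to Mather (\cite{matherStab}; see also \cite{gwpl,mondnuno}).

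\begin{itemize}
\item[(M1)] A germ of finite singularity type has isolated critical points in its fibre. A germ is stable if and only if $\rho$ is surjective. A stable germ has a locally stable representative. If the source has dimension at least that of the target, then fold points are dense in the critical set of this representative.

\item[(M2)] A smooth stable germ is equivalent to a real analytic one, which we call a {\it model}. The model is unique up to analytic equivalence, by finite determinacy, and its complexification is stable.

\item[(M3)] Divide the branches of a holomorphic stable germ into two groups. Then there are coordinates in which the target is $V_1\times V_2$ and the two groups are $F_1\times\mathrm{id}_{V_2}$ and $\mathrm{id}_{V_1}\times F_2$, with $F_1$ and $F_2$ stable.

\item[(M4)] Let $G$ be a proper, locally stable smooth map. Every $G'$ close enough to $G$ satisfies $k\circ G'=G\circ h$ for some diffeomorphisms $h$ and $k$, with $k$ in a prescribed neighbourhood of the identity. Here we use the Whitney $C^\infty$-topology.
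\end{itemize}

\subsection{Stratification tools}\label{ssec:tools}

A pair $(X,Y)$ of disjoint submanifolds satisfies Whitney's condition (b) at $z\in Y$ if, in local coordinates,
$$
\dist(x-y,T_xX)/|x-y|\to0\quad\mbox{as } x\in X \mbox{ and } y\in Y \mbox{ tend to } z.
$$
A Whitney stratification will be a finite partition into submanifolds, not necessarily connected, with every pair satisfying (b).

Analytic sets are complex, closed and reduced. Let $X$ and $Y$ be analytic subsets of a complex manifold, with $X$ of pure dimension and $X\cap Y$ nowhere dense in $X$. We say that $X$ is {\it regular over $Y$} at $z\in Y$ if $Y$ is smooth at $z$ and one of the following holds:
\begin{itemize}
\item $z\notin X$;
\item near $z$, we have $Y\subset X$ and $(X_\reg\setminus Y,Y)$ satisfies (b) at every point.
\end{itemize}
We denote by $W(X,Y)$ the set of points of $Y$ at which $X$ is not regular over $Y$.

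\begin{theo}[Teissier, {\cite[Chapters V and VI]{teissier}}]\label{theo:teissier}
The set $W(X,Y)$ is analytic and nowhere dense in $Y$. The multiplicity of $X$ is locally constant on $Y\setminus W(X,Y)$.
\end{theo}

The theorem is usually stated for $Y\subset X$. A component of $Y$ not contained in $X$ contributes to $W(X,Y)$ only its intersection with $X\cup\Sing Y$, so the general case follows. Multiplicity is additive over components and upper semicontinuous. Therefore, {\it if $X$ is regular over $Y$ at $z$, so is any union of irreducible components of the germ $(X,z)$}.

\begin{theo}[\cite{mostowski,parusinski}; see also \cite{nguyenvalette}]\label{theo:lipschitz}
Let $X,Y,Z$ be analytic subsets of an open set in $\C^m$. There is a dense set of points $z\in Z_\reg$ with the following property. For every $v\in T_zZ$ there is a Lipschitz vector field $\xi$ near $z$ in $\C^m$, with $\xi(z)=v$, which is tangent to $X_\reg$ and to $Y_\reg$.
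\end{theo}

This is a consequence of the existence of Lipschitz stratifications. Take such a stratification of a closed ball, compatible with $X$, $Y$ and $Z$, and let $z$ be an interior point on a stratum which is open in $Z$. The field equal to $v$ at $z$ and to $0$ on all strata of smaller dimension is Lipschitz. By the extension property of Lipschitz stratifications, it extends to a Lipschitz field on the ball tangent to all the strata.

A {\it Thom stratification} of a map $G$ consists of Whitney stratifications of its source and target with two properties. First, $G$ maps each stratum submersively into a stratum. Second, if points $x_i$ of a stratum $X$ tend to a point $x$ of a stratum $X'$, then every limit of $\ker d(G|_X)_{x_i}$ contains $\ker d(G|_{X'})_x$.

\begin{theo}[Thom's second isotopy lemma, {\cite[Chapter II]{gwpl}}]\label{theo:thom}
Let $G:N'\to P'$ have a Thom stratification, and let $\pi:P'\to I$ be a smooth map to a manifold which is a submersion on every stratum. If $G$ and $\pi$ are proper, then $G$ is locally trivial over $I$ by homeomorphisms that preserve the strata. Without properness, the same holds for the germ of $G$ at any point.
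\end{theo}

\section{Analytic sets invariant under a field of endomorphisms}\label{sec:invariant}

Let $U\subset\C^m$ be open and let $M:U\to\mathrm{End}(\C^m)$ be holomorphic. We call an analytic set $X\subset U$ {\it invariant} if
$$
M(x)\,T_xX\subset T_xX\quad\mbox{for all }x\in X_\reg.
$$
By continuity it is enough to check this on a dense subset of $X_\reg$. A set is invariant if and only if all its irreducible components are.

If $X$ is invariant and $\xi$ is a Lipschitz vector field tangent to $X_\reg$, then $M\xi$ is locally Lipschitz and tangent to $X_\reg$. We first describe the flows of such fields.

\begin{lem}\label{lem:flow}
Let $\zeta$ be a vector field with compact support in $U$ and Lipschitz constant $C$, tangent to the regular part of an analytic set $X$. Let $\Phi_s$, $s\in\R$, be its flow, and suppose that $\varepsilon=e^{C|s|}-1<1/4$. Then $\Phi_s$ preserves $X$ and $X_\reg$. Moreover, for $x\in X_\reg$ and $y\in U$, with images $x'$ and $y'$ under $\Phi_s$,
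\begin{equation}\label{eq:secant}
\dist(x-y,T_xX)\le\dist(x'-y',T_{x'}X)+3\varepsilon|x-y|.
\end{equation}
\end{lem}

\begin{proof}
Gronwall's inequality gives
\begin{equation}\label{eq:gronwall}
|\Phi_{\pm s}(a)-\Phi_{\pm s}(b)-(a-b)|\le\varepsilon|a-b|.
\end{equation}

To see that the flow preserves $X$, we may suppose that $X$ is irreducible, of dimension $d>0$. The union of the trajectories that meet $\Sing X$ is a locally Lipschitz image of $\Sing X\times\R$. It has Hausdorff dimension at most $2d-1$, so its complement in $X$ is dense in $X$. A trajectory through a point of this complement stays in $X$. Indeed, the set of times at which it lies in $X$ is closed, and it is open by tangency and uniqueness of solutions. By continuity, the flow preserves $X$.

Now let $X$ be arbitrary, let $x\in X$, and suppose that $x'=\Phi_s(x)$ is a regular point. Let $\pi$ be the orthogonal projection to $T=T_{x'}X$. For $a',b'\in X$ near $x'$ we have $|\pi(a'-b')|\ge\frac34|a'-b'|$. By \eqref{eq:gronwall},
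$$
|\pi(a-b)|\ge\big(\tfrac34(1-\varepsilon)-\varepsilon\big)|a-b|\ge\tfrac5{16}|a-b|
$$
for $a,b\in X$ near $x$. Near $x$, the set $X$ is a topological manifold of the same dimension as $T$. By invariance of domain, it is the graph of a continuous map on an open subset of $T$. A continuous map with analytic graph is holomorphic, so $x\in X_\reg$. The same argument applies to $\Phi_{-s}$.

Finally, let $w\in T_{x'}X$ be a unit vector, and write it as a limit of vectors $(b_i-x')/|b_i-x'|$ with $b_i\in X$ tending to $x'$. A subsequence of $(\Phi_{-s}(b_i)-x)/|b_i-x'|$ converges to a vector of $T_xX$, which is within $\varepsilon$ of $w$ by \eqref{eq:gronwall}. Thus $\dist(w,T_xX)\le\varepsilon|w|$ for all $w\in T_{x'}X$. Take $w$ to be the orthogonal projection of $x'-y'$ to $T_{x'}X$. Then $|w|\le(1+\varepsilon)|x-y|$, and \eqref{eq:secant} follows from \eqref{eq:gronwall}.
\end{proof}

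\begin{theo}\label{theo:invariant}
If $X$ and $Y$ are invariant, then so are $X\cap Y$, $\Sing X$ and, when it is defined, $W(X,Y)$.
\end{theo}

\begin{proof}
Let $Z$ be one of the three sets, and take $z\in Z_\reg$, $v\in T_zZ$ and $\xi$ as in Theorem \ref{theo:lipschitz}. Put $\zeta=\chi M\xi$, where $\chi$ is a smooth function with small support and equal to $1$ near $z$. The field $\zeta$ is Lipschitz and tangent to $X_\reg$ and $Y_\reg$, so Lemma \ref{lem:flow} applies to both $X$ and $Y$. We have to show that $\zeta(z)=M(z)v$ belongs to $T_zZ$.

If $Z$ is $X\cap Y$ or $\Sing X$, then the flow preserves $Z$ and we are done.

Let $Z=W(X,Y)$. A component of $Z$ contained in $\Sing Y$ is a component of $\Sing Y$, so it is invariant. We may therefore suppose that $Y$ is smooth at $z$. Then $Z\subset X\cap Y$ near $z$.

Suppose that $\zeta(z)\notin T_zZ$. For every $z_1\in Z$ near $z$ and every small enough $s\ne0$, the point $\Phi_s(z_1)$ lies in $(X\cap Y)\setminus Z$. Hence $Y\subset X$ near $\Phi_s(z_1)$ and (b) holds there. Applying $\Phi_{-s}$, we get $Y\subset X$ near $z_1$. Let $x_i\in X_\reg\setminus Y$ and $y_i\in Y$ tend to $z_1$. Condition (b) at $\Phi_s(z_1)$, together with \eqref{eq:secant} and \eqref{eq:gronwall}, gives
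$$
\limsup_{i\to\infty}\frac{\dist(x_i-y_i,T_{x_i}X)}{|x_i-y_i|}\le3(e^{C|s|}-1).
$$
Letting $s\to0$ shows that (b) holds at $z_1$. It also holds at the points of $Y\setminus Z$. Thus $X$ is regular over $Y$ at $z$, which contradicts $z\in Z$.
\end{proof}

\subsection{The strata of a holomorphic stable germ}\label{ssec:complex}

Let $F:U\to V$ be holomorphic, with $V$ open in $\C^q$, and suppose that $F|_\Sigma$ is proper with finite fibres. By (M1), a stable germ has arbitrarily small representatives of this kind. We recall the canonical stratification of $F$ (compare \cite[Chapter I]{gwpl}).

We define analytic sets $V=Y_0\supset Y_1\supset\cdots$, with $\codim Y_j\ge j$, by induction. Given $Y_j$, put $Z_j=\Sigma\cap F^{-1}(Y_j)$. Let $Y_j'$ and $Z_j'$ be the unions of the components of dimension $q-j$ of $Y_j$ and $Z_j$ respectively. Let $X_j$ be the closure of $F^{-1}(Y_j')\setminus\Sigma$. Denote by $S_j$ the set of points $y\in Y_j$ such that
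\begin{itemize}
\item[(S1)] $Y_j$ is smooth of codimension $j$ at $y$;
\item[(S2)] $F$ maps $(Z_j,x)$ isomorphically onto $(Y_j,y)$ for every $x\in\Sigma_y$;
\item[(S3)] the sets $Y_i'$, $i<j$, are regular over $Y_j$ at $y$, and the sets $Z_i'$, $i<j$, and $X_i$, $i\le j$, are regular over $Z_j$ at every $x\in\Sigma_y$.
\end{itemize}
We set $Y_{j+1}=Y_j\setminus S_j$. Explicitly, $Y_{j+1}$ is the union of the following sets:
\begin{itemize}
\item[(a)] the components of $Y_j$ not in $Y_j'$, the set $\Sing Y_j$, and the sets $W(Y_i',Y_j)$, $i<j$;
\item[(b)] the images under $F$ of the components of $Z_j$ not in $Z_j'$, of $\Sing Z_j$, of $W(Z_i',Z_j)$, $i<j$, and of $W(X_i,Z_j)$, $i\le j$;
\item[(c)] the image $F(B_j)$, where $B_j$ is the closure of the set of points of $(Z_j')_\reg\cap F^{-1}((Y_j')_\reg)$ at which $F|_{Z_j'}$ is not an immersion.
\end{itemize}
Since $F|_\Sigma$ is finite, $B_j$ is empty or analytic of pure dimension $q-j-1$. By Theorem \ref{theo:teissier} and the finite mapping theorem, all the above sets are analytic of dimension less than $q-j$, so the induction continues. Observe that $Y_1=F(\Sigma)$.

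The manifolds $S_j$ in the target, together with $\Sigma\cap F^{-1}(S_j)$ and $F^{-1}(S_j)\setminus\Sigma$ in the source, form a Thom stratification of $F$. Indeed, the Whitney conditions in the target and at critical points are given by (S3). The condition on kernels is vacuous at critical points by (S2). Near any other point, $F$ is a submersion and the source stratification is the pull-back of that of the target.

We write $c_F(y)=j$ when $y\in S_j$. The function $c_F$ is upper semicontinuous. The construction is local, so $c_F(y)$ depends only on the equivalence class of the germ of $F$ over $y$. We call the germ of $S_j$ at $y$ the {\it stratum} of that multi-germ.

\begin{lem}\label{lem:branches}
The stratum of a stable multi-germ is contained in the stratum of the multi-germ formed by any subset of its branches.
\end{lem}

\begin{proof}
Write the germ $F$ as in (M3). It is enough to prove that
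$$
c_F(y_1,y_2)=c_{F_1}(y_1)+c_{F_2}(y_2),
$$
since two upper semicontinuous integer functions are locally constant on any set where their sum is constant. We use superscripts for the sets attached to $F_1$ and $F_2$, and show by induction that $Y_j=\bigcup_{a+b=j}Y_a^1\times Y_b^2$.

Suppose that this holds up to $j$, and let $y=(y_1,y_2)\in Y_j$. If $c_{F_1}(y_1)+c_{F_2}(y_2)=j$, then (S1)--(S3) hold at $y$, because products of Whitney stratifications are Whitney stratifications.

Conversely, let $y\in S_j$. The germ $(Y_j,y)$ is smooth, hence irreducible, so it equals some $Y_a^1\times Y_b^2$ with $a+b=j$. The two factors are smooth, of codimensions $a$ and $b$. Near a critical point $(x_1,y_2)$ over $y$ we have $Z_j=Z_a^1\times Y_b^2$, so $F_1$ satisfies (S2) at $y_1$ with index $a$. Let $E$ be one of the sets which (S3) requires to be regular over $Y_a^1$ or $Z_a^1$. Locally, $E\times Y_b^2$ is a union of components of one of the sets which (S3) requires to be regular over $Y_j$ or $Z_j$. By the observation after Theorem \ref{theo:teissier}, $E\times Y_b^2$ is regular over $Y_a^1\times Y_b^2$ or $Z_a^1\times Y_b^2$. Fixing the second coordinate gives the regularity of $E$. Thus $c_{F_1}(y_1)=a$, and similarly $c_{F_2}(y_2)=b$. This proves the formula for $Y_{j+1}$.
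\end{proof}

We can now prove that the strata are modular. The proof transfers multiplication by a function on the source to an endomorphism of the tangent bundle of the target. For unfoldings of functions, this is the idea behind the well-known multiplication on the tangent bundle of the base (see \cite{hertling}).

\begin{theo}\label{theo:modular}
Let $F$ be a holomorphic stable multi-germ with target $(\C^q,0)$ and stratum $S$. Then $\ker\rho\subset T_0S$, and $\rho(T_0S)$ is a submodule of $Q(F)$.
\end{theo}

\begin{proof}
Let $v\in\ker\rho$, so $v=dF(\xi)+\sum F_i\sigma_i$, where the $F_i$ are the components of $F$ and $\sigma_i\in\theta(F)$. By stability, $\sigma_i=dF(\xi_i)+\eta_i\circ F$. The vector field $\eta=v-\sum y_i\eta_i$ then satisfies $\eta\circ F=dF(\xi+\sum F_i\xi_i)$. Its flow lifts to the source, so it preserves $c_F$. Hence $v=\eta(0)\in T_0S$.

Let $\varphi$ be a function germ on the source and let $e_1,\ldots,e_q$ be the standard basis of $\C^q$. By stability, $\varphi e_i=dF(\beta_i)+\mu_i\circ F$. Let $\beta$ and $M$ be the matrices with columns $\beta_i$ and $\mu_i$, so that
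\begin{equation}\label{eq:mult}
\varphi\,\mathrm{Id}=dF\cdot\beta+M\circ F.
\end{equation}
Then $M$ is a field of endomorphisms on the target and $\widetilde M=\varphi\,\mathrm{Id}-\beta\cdot dF$ is one on the source. It follows from \eqref{eq:mult} that
\begin{equation}\label{eq:related}
dF\cdot\widetilde M=(M\circ F)\cdot dF.
\end{equation}
We take a small locally stable representative $F:U\to V$ on which these identities hold. Invariance refers to $\widetilde M$ in $U$ and to $M$ in $V$.

\medskip
$\bullet$ {\it The critical set is invariant.} This is clear if $\Sigma=U$. Otherwise, by (M1), it is enough to consider a fold point $x$. By the normal form of a fold, each vector in $T_x\Sigma$ is the value of a holomorphic field $\xi$ near $x$ with $dF(\xi)=\eta\circ F$ for some $\eta$. By \eqref{eq:related}, $dF(\widetilde M\xi)=(M\eta)\circ F$. The flow of $\widetilde M\xi$ therefore preserves $\Sigma$, and $\widetilde M(x)\xi(x)\in T_x\Sigma$.

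\medskip
$\bullet$ {\it If $Y\subset V$ is invariant, so is $F^{-1}(Y)$.} By \eqref{eq:related}, the graph of $F$ is invariant for $\widetilde M\oplus M$ on $U\times V$. By Theorem \ref{theo:invariant}, so is its intersection with $U\times Y$. The projection to $U$ identifies this intersection with $F^{-1}(Y)$.

\medskip
$\bullet$ {\it If $Z\subset\Sigma$ is invariant, so is $F(Z)$.} At a dense set of points, the tangent space to $F(Z)$ has the form $dF(T_xZ)$ with $x\in Z_\reg$, and we apply \eqref{eq:related}.

\medskip
We now show by induction that each $Y_j$ is invariant. This is clear for $Y_0=V$. Suppose that $Y_0,\ldots,Y_j$ are invariant. By the above and Theorem \ref{theo:invariant}, so are $Z_i$, $Y_i'$, $Z_i'$ and $X_i$ for $i\le j$; note that $X_i$ is a union of components of $F^{-1}(Y_i')$. For the same reasons, all the sets in (a) and (b) are invariant. For (c), let $x$ be a general point of $B_j$. The space $dF(T_xZ_j')$ has dimension at most $q-j-1$. It contains $dF(T_xB_j)=T_{F(x)}F(B_j)$, which has dimension $q-j-1$. The two spaces are thus equal, and the first is preserved by $M$ by \eqref{eq:related}. Hence $Y_{j+1}$ is invariant.

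It follows that $M(0)T_0S\subset T_0S$. Finally, \eqref{eq:mult} gives $\varphi\,\rho(v)=\rho(M(0)v)$ for all $v\in\C^q$, so $\varphi\,\rho(T_0S)\subset\rho(T_0S)$.
\end{proof}

The following consequence is not needed later. Let $H$ be the set of forms of degree $d\ge2$ on $\C^n$ with an isolated critical point, and fix $d'\ge\max\{d,n(d-2)\}$. Let $A_-$ and $A_+$ be spanned by the monomials of degrees $1,\ldots,d-1$ and $d,\ldots,d'$ respectively. For $h\in H$, consider the germ at the origin of the unfolding
$$
F_h(x,a)=(h(x)+a(x),a),\quad a\in A_-\oplus A_+.
$$
It is stable, since the Milnor algebra of $h$ vanishes in degrees above $n(d-2)$. Let $F_h^-$ be the unfolding obtained by taking $a\in A_-$.

\begin{cor}\label{cor:forms}
For $h$ in an open dense subset of $H$, the germ $F_h$ is topologically equivalent to $F_h^-\times\mathrm{id}_{A_+}$.
\end{cor}

\begin{proof}
For $h'\in H$ near $h$, the germ of $F_h$ over $(0,h'-h)$ is a translate of $F_{h'}$. Thus $h\mapsto c_{F_h}(0)$ is upper semicontinuous, and so locally constant on an open dense set. For $h$ in that set, $T_0S$ contains $(0,a)$ for every form $a$ of degree $d$. By Theorem \ref{theo:modular}, it contains $\{0\}\times A_+$. The projection of the target to $A_+$ is then a submersion on $S$ near the origin. By the Whitney conditions it is a submersion on all the strata there, and Theorem \ref{theo:thom} applies.
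\end{proof}

For ternary cubics and binary quartics, this is contained in Looijenga's theorem \cite{looijenga}. Damon \cite{damonTop} obtained results of this kind when the unfolding by terms of lower weight is finitely determined. No such hypothesis is needed here.

\subsection{The strata of a real stable map}\label{ssec:real}

The real points of the sets $S_j$ cannot be used directly to stratify a smooth map, because they also depend on the non-real critical points of a model. Lemma \ref{lem:branches} allows us to disregard those points.

\begin{prop}\label{prop:real}
A proper, locally stable smooth map $G$ has a Thom stratification with the following properties. The regular values form one stratum. If $D$ is the stratum through a point $y$ of the target and $g$ is the germ of $G$ over $y$, then $\ker\rho\subset T_yD$ and $\rho(T_yD)$ is a submodule of $Q(g)$.
\end{prop}

\begin{proof}
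For a critical value $y$, let $F$ be the complexification of a model of the germ of $G$ over $y$, and put $c(y)=c_F(0)\ge1$. This is well defined by (M2). Put $c(y)=0$ at regular values. We take as strata the sets
$$
D_j=c^{-1}(j),\qquad \Sigma\cap G^{-1}(D_j),\qquad G^{-1}(D_j)\setminus\Sigma.
$$

Fix a critical value and use the coordinates of a model, so that this value is the origin. Choose a representative of $F$ that commutes with complex conjugation. Its strata are preserved by conjugation. Their real points therefore form manifolds, whose complexified tangent spaces are those of the complex strata. As $G$ is proper, its critical points over a real point $y$ near $0$ are the real critical points of $F$ over $y$.

For such a point $y$, let $S(y)$ be the stratum of the germ of $F$ over $y$. Let $S'(y)$ be the stratum of the multi-germ formed by the branches at the real critical points (the whole target if there are none). By Lemma \ref{lem:branches}, $S(y)\subset S'(y)$, so
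$$
c(y)=\codim S'(y)\le c_F(y).
$$
If $y\notin S(0)$, then $c(y)\le c_F(y)<c(0)$. If $y\in S(0)$, then by (S2) there is exactly one critical point over $y$ near each critical point over $0$. Being unique, it is real, so $c(y)=c(0)$. Thus $D_{c(0)}$ coincides near $0$ with $S(0)\cap\R^q$. In particular, the $D_j$ are manifolds. By (S2), the sets $\Sigma\cap G^{-1}(D_j)$ are manifolds mapped to $D_j$ by local diffeomorphisms.

The same description, applied at a nearby real point $y$, gives
$$
D_{c(y)}=S'(y)\cap\R^q\supset S(y)\cap\R^q
$$
as germs at $y$. Consequently, at each nearby real point of the target or of the source, the tangent space to the new stratum contains the real part of the tangent space to the complex stratum. At $0$ and at the critical points over $0$, the new strata are the real parts of the complex ones. Condition (b) at these points now follows from condition (b) for the finitely many complex strata. The remaining conditions for a Thom stratification hold for the same reasons as in \S\ref{ssec:complex}.

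Finally, $Q(F)$, $T_0S(0)$ and the map $\rho$ for $F$ are the complexifications of $Q(g)$, $T_0D$ and the map $\rho$ for $g$. The last assertion follows from Theorem \ref{theo:modular}.
\end{proof}

\section{Linear projections of a submanifold}\label{sec:projections}

We return to the compact submanifold $N\subset\R^m$ and fix a smooth map $f:N\to\R^p$. Let $A_d$ be the space of polynomial maps $\R^m\to\R^p$ of degree at most $d$, where $d\ge1$, and let $L\subset A_d$ be the space of linear maps. For $a\in A_d$ we write
$$
f_a=f+a|_N.
$$

The next two lemmas are a version of Mather's argument in \cite{matherGP}; an algebraic form of it is given in \cite{be}.

\begin{lem}\label{lem:sard}
Let $\Psi:P\times\Lambda\to P'$ be a smooth map and let $D\subset P'$ be a submanifold. For almost every $\lambda\in\Lambda$, and every $y$ with $z=\Psi(y,\lambda)\in D$,
$$
d\Psi(0\times T_\lambda\Lambda)\subset d\Psi(T_yP\times0)+T_zD.
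$$
\end{lem}

\begin{proof}
Locally, $\Psi^{-1}(D)$ is the zero set of the composite $h$ of $\Psi$ with a submersion defining $D$. The inclusion says that $\ker dh$ projects onto $T_\lambda\Lambda$. Let $E_r$ be the set of zeros of $h$ at which $dh$ has rank $r$. Near a point of $E_r$, some $r$ components of $h$ define a manifold $E\supset E_r$ whose tangent space at each point of $E_r$ is $\ker dh$. Countably many such manifolds cover $E_r$. We apply Sard's theorem to their projections to $\Lambda$.
\end{proof}

\begin{lem}\label{lem:constants}
Let $g$ be a multi-germ from $N$ to $\R^p$, and let $Q$ be a finite dimensional quotient module of $\theta(g)/dg(\theta)$. Then $Q$ is spanned by the classes of polynomial maps $\R^m\to\R^p$. If the class of every linear map is the class of a constant, then $Q$ is spanned by the constants.
\end{lem}

\begin{proof}
By Nakayama's lemma, the class of an element of $\theta(g)$ depends only on a finite jet at the finitely many source points. Polynomials realise all such jets. Under the second hypothesis, the span of the constants is closed under multiplication by the coordinates of $\R^m$, so it contains the classes of all polynomial maps.
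\end{proof}

Since $N$ and $f$ are only smooth, we have to exclude the germs that admit no stable unfolding.

\begin{prop}\label{prop:fst}
For almost every $\ell\in L$, the map $f_\ell$ has finite singularity type at every point of $N$.
\end{prop}

\begin{proof}
Put $k=p+1$. Let $J$ be the space of $k$-jets of maps $(\R^n,0)\to(\R^p,0)$ in coordinates $u=(u_1,\ldots,u_n)$, and let $R=\R[u]/\m^k$, where $\m=(u)$. We define $Q(g)$ for formal maps over any field in the same way as for germs. By Nakayama's lemma, $\dim Q(g)=\infty$ if and only if
\begin{equation}\label{eq:infinite}
\dim Q(g)/\m^jQ(g)\ge j\quad\mbox{for all }j.
\end{equation}
These conditions are polynomial equations in the Taylor coefficients of $g$. Let $\Gamma\subset J$ be the set of $k$-jets of real formal maps satisfying \eqref{eq:infinite}. It contains the jet of every smooth germ which is not of finite singularity type.

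\medskip
\noindent{\it Claim. The set $\Gamma$ is covered by finitely many submanifolds $D\subset J$ with the following property. For $z\in D$, the submodule $P_z\subset R^p$ generated by the image of $T_zD$ and by the $\partial z/\partial u_i$ has codimension at least $k$.}

\medskip
Let $Y\subset J$ be an irreducible real algebraic set in which $\Gamma\cap Y$ is Zariski dense. By Noetherian induction, it is enough to find a non-empty Zariski open set $D$ of non-singular points of $Y$ with the above property.

Let $\mathcal A$ be the real polynomial ring in all the Taylor coefficients. Let $\mathfrak a$ be the ideal of polynomials that vanish on all formal maps satisfying \eqref{eq:infinite} with $k$-jet in $Y$. By density, the domain $\R[Y]$ injects in $\mathcal A/\mathfrak a$. Hence it injects in $\mathcal A/\mathfrak p$ for some prime $\mathfrak p\supset\mathfrak a$. Let $K$ be an algebraic closure of the fraction field of $\mathcal A/\mathfrak p$. The images in $K$ of the Taylor coefficients define a formal map $g\in K[[u]]^p$. It satisfies \eqref{eq:infinite}, and its $k$-jet is a generic point of $Y$.

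The support of $Q(g)$ has positive dimension, so it contains an irreducible curve. Normalising this curve gives a non-zero $\gamma\in(tK[[t]])^n$ such that $g(\gamma)=0$ and $dg(\gamma)$ has rank less than $p$. Choose a non-zero row vector $\lambda\in K[[t]]^p$ with $\lambda\cdot dg(\gamma)=0$, and set
$$
P=\{\sigma\in K[[u]]^p:\lambda\cdot\sigma(\gamma)=0\}.
$$
This is a submodule that contains the $\partial g/\partial u_i$. The quotient $K[[u]]^p/P$ is a non-zero submodule of $K[[t]]$, on which some $u_i$ acts as a non-zero element of $tK[[t]]$. It therefore has infinite length. By Nakayama's lemma, $P+\m^kK[[u]]^p$ has codimension at least $k$.

Let $\delta$ be an $\R$-derivation of $K$, acting on the coefficients of power series. Applying it to $g(\gamma)=0$ gives
$$
(\delta g)(\gamma)+dg(\gamma)\,\delta\gamma=0,
$$
so $\delta g\in P$. Every derivation $\R(Y)\to K$ extends to $K$. Hence the $k$-jets of the $\delta g$ fill the tangent space to $Y$ at the generic point $j^kg$. The required bound on the codimension thus holds at the generic point. It is expressed by the vanishing of minors of a matrix of rational functions on $Y$, so it holds on a non-empty Zariski open subset of $Y$. This proves the claim.

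\medskip
In a chart of $N$, let $\Psi(x,\ell)\in J$ be the $k$-jet at $0$ of $u\mapsto f_\ell(x+u)-f_\ell(x)$. Take $\ell$ outside the null sets given by Lemma \ref{lem:sard} for the manifolds $D$ of the claim and for the charts of a finite atlas. Suppose that $z=\Psi(x,\ell)\in D$. Modulo constants and $\m^k$, the derivatives of $\Psi$ with respect to $x$ are the $\partial z/\partial u_i$, and its derivatives with respect to $\ell$ are the restrictions of the linear maps to $N$. Thus every linear map has the same class in $R^p/P_z$ as some constant. Lemma \ref{lem:constants} gives $\dim R^p/P_z\le p<k$, a contradiction. Therefore $\Psi(\cdot,\ell)$ avoids $\Gamma$.
\end{proof}

\subsection{Topological stability of the projections}\label{ssec:stability}

\begin{theo}\label{theo:main}
Let $N\subset\R^m$ be a compact smooth submanifold without boundary, and let $f:N\to\R^p$ be a smooth map. The linear maps $\ell:\R^m\to\R^p$ for which $f+\ell|_N$ is not topologically stable form a closed set of measure zero. In particular, almost every linear projection of $N$ to $\R^p$ is topologically stable.
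\end{theo}

\begin{proof}
Topological stability is an open condition by its definition, so the set is closed. We show in three steps that it has measure zero.

\medskip
\noindent{\it The stable unfolding}\\
Consider the proper map
$$
G_d:N\times A_d\to\R^p\times A_d,\qquad G_d(x,a)=(f_a(x),a).
$$
Its critical points over $(y,a)$ are those of $f_a$ over $y$. Suppose that there are finitely many, and let $Q_{y,a}$ be the module $Q$ of the germ of $f_a$ over $y$. Restriction to $N\times\{a\}$ identifies the module $Q$ of the germ of $G_d$ over $(y,a)$ with $Q_{y,a}$. Under this identification,
\begin{equation}\label{eq:rho}
\rho(v,b)=[\,v-b|_N\,],\qquad (v,b)\in\R^p\times A_d.
\end{equation}
By (M1), the germ of $G_d$ over $(y,a)$ is stable if and only if $A_d$ spans $Q_{y,a}$.

By (M1) and properness, the points of the target over which $G_d$ has finitely many critical points and a stable germ form an open set. As $N$ is compact, the set $\Omega_d$ of those $a\in A_d$ for which this open set contains $\R^p\times\{a\}$ is open too. We give the restriction of $G_d$ over $\R^p\times\Omega_d$ the stratification of Proposition \ref{prop:real}.

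Suppose that $f_\ell$ has finite singularity type at every point. For each $y$, it has finitely many critical points over $y$, and $Q_{y,\ell}$ is spanned by some $A_d$ (Lemma \ref{lem:constants}). The same $d$ works for all nearby $y$. Since $f_\ell(N)$ is compact, $\ell\in\Omega_d$ for some $d$. By Proposition \ref{prop:fst}, this is the case for almost every $\ell$.

\medskip
\noindent{\it Transversality to the strata}\\
Apply Lemma \ref{lem:sard} to the inclusion of $\R^p\times(L\cap\Omega_d)$ in $\R^p\times\Omega_d$, for every $d$ and every stratum. From now on, we fix $\ell$ outside the resulting countable union of null sets, and $d$ with $\ell\in\Omega_d$.

Let $T$ be the tangent space to the stratum at a point $(y,\ell)$. By the choice of $\ell$,
$$
0\times L\subset(\R^p\times0)+T.
$$
By Proposition \ref{prop:real}, $Q_{y,\ell}/\rho(T)$ is a quotient {\it module} of $Q_{y,\ell}$. By \eqref{eq:rho}, every linear map has the same class in it as some constant. Lemma \ref{lem:constants} gives $Q_{y,\ell}=\rho(\R^p\times0)+\rho(T)$. As $\ker\rho\subset T$, we get
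$$
(\R^p\times0)+T=\R^p\times A_d.
$$
Thus the embedding $i_0:\R^p\to\R^p\times\Omega_d$, $i_0(y)=(y,\ell)$, is transverse to all the strata.

\medskip
\noindent{\it Topological triviality}\\
The rest of the argument is the usual one (\cite[Chapter IV]{gwpl}). Let $B\subset\Omega_d$ be an open ball centred at $\ell$, and let $G:N\times B\to\R^p\times B$ be the restriction of $G_d$. Choose a smooth function $\chi$ with compact support in $B$ and $\chi(\ell)=1$. For a smooth map $g:N\to\R^p$, set
$$
G'(x,a)=\big(f_a(x)+\chi(a)(g(x)-f_\ell(x)),\,a\big).
$$
This map agrees with $G$ outside a fixed compact set. If $g$ is close enough to $f_\ell$, then (M4) gives $k\circ G'=G\circ h$, with $k$ as close to the identity as we wish. The restriction of $G'$ over $i_0(\R^p)$ is $g$. Hence $g$ is smoothly equivalent to the restriction of $G$ over $i_1(\R^p)$, where $i_1=k\circ i_0$.

Put $i_t=i_0+t(i_1-i_0)$ for $t\in I=(-1,2)$. Transversality to a Whitney stratification of the target is an open condition in the Whitney $C^1$-topology. So, for $k$ close enough to the identity, each $i_t$ is a closed embedding transverse to all the strata. We may also suppose that $|i_t-i_0|$ is bounded by half the radius of $B$.

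Use $(y,t)\mapsto(i_t(y),t)$ to identify $\R^p\times I$ with a closed submanifold of $\R^p\times B\times I$, and let $\widetilde N$ be its preimage under $G\times\mathrm{id}_I$. This submanifold is transverse to the target strata, and $G$ maps strata submersively to strata. Hence $\widetilde N$ is a submanifold transverse to the source strata. Intersecting with the strata gives a Thom stratification of the proper map
$$
\widetilde G:\widetilde N\to\R^p\times I.
$$
Indeed, transverse intersection preserves the Whitney conditions, and the kernels in Thom's condition do not change. The projection to $I$ is a submersion on each target stratum, because each $i_t$ is transverse to the strata.

By the bound on $|i_t-i_0|$, the image of $\widetilde G$ lies in $E\times I$ for some compact set $E\subset\R^p$. We may therefore replace $\R^p$ by the sphere $\R^p\cup\{\infty\}$, adding $\{\infty\}\times I$ as a stratum. The projection to $I$ is now proper. By Theorem \ref{theo:thom}, the restrictions of $\widetilde G$ over $t=0$ and $t=1$ are topologically equivalent, by a homeomorphism of the target that fixes $\infty$. These restrictions are $f_\ell$ and a map smoothly equivalent to $g$. Thus $f_\ell$ is topologically stable.
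\end{proof}

\begin{rem}
(1) Outside the nice dimensions, topological stability cannot be replaced by stability in Theorem \ref{theo:main}. Take $f$ in an open set of maps that are not stable, and embed $N$ as the graph of $f$. Then a non-empty open set of linear projections consists of maps that are not stable.

(2) By Fubini's theorem, for every $d\ge1$, almost every polynomial map $\R^m\to\R^p$ of degree at most $d$ restricts to a topologically stable map on $N$.

(3) The theorem also holds in the setting of \cite{brucekirk}. If $e:N\to\R^m$ is a locally stable map of a compact manifold and $p\le m$, then $\ell\circ e$ is topologically stable for almost every $\ell$. Indeed, with $f_a=a\circ e$, the proofs use the fact that $N$ is embedded only in the first assertion of Lemma \ref{lem:constants}, applied to germs $g$ of $f_\ell$. At any finite set, each element of $\theta(e)$ has the form $de(\xi)+\eta\circ e$. When $\ell$ is surjective, applying $\ell$ shows that each element of $\theta(g)$ has the form $dg(\xi)+b\circ e$, with $b$ a smooth map $\R^m\to\R^p$. In a finite dimensional quotient module we may take $b$ to be polynomial, which is that assertion.
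\end{rem}

\end{document}
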